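\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\sS}{\mathsf S}
\newcommand{\T}{\mathbb T}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\ula}{{\underline{\lambda}}}
\newcommand{\umu}{{\underline{\mu}}}
\newcommand{\ii}{{\mathbf i}}
\newcommand{\dd}{{\mathbf d}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\wo}{\bar w_0}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

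\title{Cluster monomials in tensor product bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Mirkovi\'c--Vilonen bases of $\C[N]$ and of tensor products contain all cluster monomials. We also prove that cluster monomials are classes of simple modules over quiver Hecke algebras of every symmetrizable type.
\end{abstract}

\maketitle

\section{Introduction}

Tensor products of simple modules carry distinguished bases from three sources. The canonical basis is defined algebraically, by Lusztig \cite{Lu92, Lu93} in finite type and by Bao and Wang \cite{BW} in Kac--Moody type. A second basis comes from the categorifications of Zheng \cite{Z08} and Webster \cite{We15}, and in the case of one factor from quiver Hecke algebras \cite{KL, R08}. The third is the Mirkovi\'c--Vilonen (MV) basis, given by the geometric Satake correspondence \cite{MV, FKK, GS15, BGL}. The last two have built-in positivity, but their elements are hard to compute.

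Bao and Wang draw attention to the problem of deciding when a positive basis is the canonical one. For highest weight modules of symmetric type, categorification in characteristic zero does give the canonical basis \cite[Theorem~2.12]{BW}, and Fang and He \cite{FH1, FH2} have since extended the resulting positivity much further. In general the bases differ. The basis from categorification depends on the characteristic \cite{Wi}, and the MV basis is not the dual canonical basis \cite{FKK, BKK}.

The bases are expected to share the cluster monomials of Fomin and Zelevinsky \cite{FZ1}, which can be computed by mutation. In the coordinate ring of a unipotent group, cluster monomials are known to lie in the dual semicanonical basis \cite{GLS} and in the dual canonical basis \cite{KKKO, Q1, Q3, Mc}. For the MV basis of $\C[N]$ the conjecture goes back to Anderson and Kogan \cite{AK} in type $A$; see \cite{BKK, Kam} for the general case. The best result we know of is due to Baumann, Gaussent and Littelmann \cite{BGL}, and it covers the initial clusters of certain reduced words. For quiver Hecke algebras, the theorem of Kang, Kashiwara, Kim and Oh \cite{KKKO} that cluster monomials are classes of simple modules requires the algebra to be symmetric. Initial clusters in the general case are studied in \cite{KKOP1, KKOP4}.

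We prove the conjecture on the MV basis for every semisimple group, together with its extension to tensor products with any number of factors (Theorem~\ref{th:MV}). We also show that every MV basis element has a positive Laurent expansion in every cluster, with a leading exponent that obeys the tropical mutation rule. In types $ADE$ the same holds for the dual canonical bases of tensor products, so the two bases agree on all cluster monomials (Theorem~\ref{th:CB}). Finally, we extend the theorem of \cite{KKKO} to arbitrary quiver Hecke algebras of symmetrizable Kac--Moody type, over any field (Theorem~\ref{th:KLR}).

All three results follow from one criterion, Theorem~\ref{th:crit}, for bases that have nonnegative structure constants and are stable under the twist automorphism. Its two ingredients are adapted from Qin's work on triangular bases. He uses positivity to carry degrees across a mutation in \cite{Q1}, and compares highest and lowest terms through the twist in \cite{Q2, Q3}. Triangular bases are defined by a bar involution, and for unipotent groups they are the dual canonical bases. Our criterion involves no quantization, which is why it applies to the other bases. For tensor invariants the twist is essentially the cyclic rotation of the factors, as found by Goncharov and Shen \cite{GS19}. For quiver Hecke algebras it is the duality of Kashiwara, Kim, Oh and Park \cite{KKOP2, KKOP3}.

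\section{Cluster monomials in tensor products}

We write $\N=\Z_{\ge0}$. A basis of a $\C$-algebra is called \emph{positive} if its structure constants lie in $\N$.

\subsection{Pointed bases}

Let $\A$ be a skew-symmetrizable cluster algebra of geometric type over $\C$, with its frozen variables inverted \cite{FZ1, FZ4}. A seed $t$ consists of variables $x_1,\ldots,x_\ell$ and of the columns $\beta_k\in\Z^\ell$ of an exchange matrix, where $k$ runs over the set $K$ of mutable indices. We assume that the $\beta_k$ are linearly independent, a condition preserved by mutation \cite{BFZ}. Put $y_k=x^{\beta_k}$. The \emph{cluster monomials} of $t$ are the $x^\dd$ with $d_k\ge0$ for all $k\in K$. Each $f\in\A$ is a Laurent polynomial in the variables of $t$, so we may speak of its terms and exponents at $t$.

Let $\ep_1,\ldots,\ep_\ell$ be the standard basis of $\Z^\ell$, and let $[\dd]_+$ be the coordinatewise maximum of $\dd$ and $0$. The mutation $t'$ of $t$ at $k$ replaces $x_k$ by
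$$
x_k'=x_k^{-1}\big(x^{[\beta_k]_+}+x^{[-\beta_k]_+}\big),
$$
and it has $\beta_k'=-\beta_k$. Define bijections $\psi,\phi$ of $\Z^\ell$ by
$$
\psi(\dd)=\dd-2d_k\ep_k+d_k[\beta_k]_+,\qquad \phi(\dd)=\psi(\dd)+[-d_k]_+\beta_k .
$$
The map $\phi$ is the tropical mutation. It is linear on each of the half-spaces $d_k\ge0$ and $d_k\le0$.

\begin{lem}\label{lem:string}
Let $f\in\A$, and let $x^\dd P(y_k)$ be the sum of the terms of $f$ at $t$ with exponents in $\dd+\Z\beta_k$. Then
\begin{equation}\label{eq:string}
(x')^{\psi(\dd)}(1+y_k^{-1})^{d_k}P(y_k)
\end{equation}
is the sum of the terms of $f$ at $t'$ with exponents in $\psi(\dd)+\Z\beta_k$. In particular, the Laurent polynomial $P(y_k)$ is divisible by $(1+y_k)^{[-d_k]_+}$.
\end{lem}

\begin{proof}
The exchange relation shows that $x^\dd P(y_k)$ equals \eqref{eq:string}. The $k$-th coordinate of $\beta_k$ is zero, so $y_k=(x')^{\beta_k}$ and $\psi$ permutes the cosets of $\Z\beta_k$. The first assertion is therefore clear for $(1+y_k)^af$ with $a$ large. It follows for $f$, since multiplication by $1+y_k$ respects the decomposition by cosets at both seeds. The second assertion holds because \eqref{eq:string} is a Laurent polynomial.
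\end{proof}

Write $\ee\preceq\dd$ if $\ee\in\dd+\sum_{k\in K}\N\beta_k$. Following \cite{Q1, Q2}, we call $f$ \emph{pointed} at $t$, of degree $\deg^tf=\dd$, if $x^\dd$ has coefficient $1$ in $f$ and all exponents of $f$ are $\preceq\dd$. Reversing the order defines \emph{copointed} elements and their codegrees. A basis is pointed at $t$ if its elements are pointed with distinct degrees, and similarly for copointed.

We shall use the following theorem, conjectured in \cite{FZ4} and proved in \cite{GHKK} (see also \cite{NZ}). Every cluster monomial $f$ is pointed at every seed, and for every mutation
\begin{equation}\label{eq:trop}
\deg^{t'}f=\phi(\deg^tf).
\end{equation}

\begin{lem}\label{lem:expand}
Let $B$ be a basis of $\A$ and let $t$ be a seed.
\begin{enumerate}
\item Suppose that $B$ is pointed at $t$ and that all exponents of $f=\sum_{b\in B}c_bb$ are $\preceq\dd$. Then $\deg^tb\preceq\dd$ whenever $c_b\ne0$. If $\deg^tb=\dd$, then $c_b$ is the coefficient of $x^\dd$ in $f$. The same holds for copointed bases with the order reversed.
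\item Suppose that $B$ is positive and contains the cluster monomials of $t$. Then the Laurent coefficients at $t$ of every $b\in B$ lie in $\N$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\deg^tb$ is maximal among the $b$ with $c_b\ne0$, then $x^{\deg^tb}$ has coefficient $c_b$ in $f$. This gives (1). For (2), choose a cluster monomial $x^\dd$ such that $x^\dd b$ is a linear combination of cluster monomials of $t$. The coefficients of this combination are structure constants of $B$.
\end{proof}

\subsection{Twists and positivity}

By a \emph{twist} we mean an algebra automorphism $\tau$ of $\A$ which sends cluster monomials to cluster monomials and satisfies, for every seed $t$ with variables $x_1,\ldots,x_\ell$,
\begin{equation}\label{eq:twist}
\deg^t\tau(x_j)=-\ep_j\qquad(1\le j\le\ell).
\end{equation}

\begin{thm}\label{th:crit}
Let $\tau$ be a twist, and let $B$ be a positive basis of $\A$ with $\tau(B)\subseteq B$. Suppose that $B$ is pointed at one seed and contains the cluster monomials of that seed.
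\begin{enumerate}
\item The basis $B$ contains all cluster monomials.
\item The basis $B$ is pointed at every seed, and all its elements satisfy \eqref{eq:trop}.
\item The Laurent coefficients of every element of $B$ at every seed lie in $\N$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that $B$ is pointed at $t$ and contains the cluster monomials of $t$, and let $t'$ be the mutation at $k$. We prove the same two properties at $t'$, together with \eqref{eq:trop}. The theorem then follows by induction and Lemma~\ref{lem:expand}(2).

\smallskip
\emph{Step 1: $B$ is copointed at $t$.}
Let $b=\sum c_\ee x^\ee\in B$. By \eqref{eq:twist},
$$
\tau(b)=\sum c_\ee\, x^{-\ee}Q_\ee ,
$$
where each $Q_\ee$ is a power series in the $y_j$ with constant term $1$. Hence the maximal exponents of $\tau(b)$ are the negatives of the minimal exponents of $b$, with the same coefficients. As $\tau(b)\in B$ is pointed, $b$ is copointed of codegree $-\deg^t\tau(b)$. These codegrees are distinct because $\tau$ is injective.

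\smallskip
\emph{Step 2: $B$ contains the cluster monomials of $t'$.}
Such a monomial has the form $f=x^\dd(1+y_k)^a$ with $a=-d_k\ge0$. Let $b\in B$ occur in the expansion of $f$. By Step~1 and both forms of Lemma~\ref{lem:expand}(1), every exponent $\ee$ of $b$ satisfies
$$
\dd+a\beta_k\preceq\ee\preceq\dd .
$$
The $\beta_j$ are linearly independent, so $b=x^\dd P(y_k)$ for a polynomial $P$ of degree at most $a$. By Lemma~\ref{lem:string}, $P$ is divisible by $(1+y_k)^a$. Since $b$ is pointed, we get $b=f$.

\smallskip
\emph{Step 3: $B$ is pointed at $t'$.}
Let $b\in B$, and put
$$
\dd=\deg^tb,\qquad M=x^{[\dd]_+}\cdot\tau\big(x^{[-\dd]_+}\big).
$$
The two factors of $M$ are cluster monomials and belong to $B$. Their degrees at $t$ are $[\dd]_+$ and $-[-\dd]_+$, and at most one of these has a nonzero $k$-th coordinate. Thus $M$ is pointed at $t$ of degree $\dd$, and by \eqref{eq:trop} it is pointed at $t'$ of degree $\phi(\dd)$.

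By positivity and Lemma~\ref{lem:expand}(1), $M-b$ is an $\N$-linear combination of elements of $B$. By Step~2 and Lemma~\ref{lem:expand}(2), all elements of $B$ have nonnegative coefficients at $t'$. So every exponent of $b$ at $t'$ is an exponent of $M$, and is therefore $\preceq\phi(\dd)$ in the order of $t'$.

It remains to find the coefficient of $(x')^{\phi(\dd)}$ in $b$. Let $P$ be attached to $b$ and $\dd$ as in Lemma~\ref{lem:string}. It is a polynomial with $P(0)=1$, of some degree $a\ge[-d_k]_+$. By \eqref{eq:string}, the vector
$$
\psi(\dd)+a\beta_k=\phi(\dd)-(a-[-d_k]_+)\beta_k'
$$
is an exponent of $b$ at $t'$. This forces $a=[-d_k]_+$, and hence $P=(1+y_k)^a$. The coefficient is then $1$ by \eqref{eq:string}. Thus $b$ is pointed at $t'$ of degree $\phi(\dd)$, and these degrees are distinct because $\phi$ is injective.
\end{proof}

\subsection{Cluster algebras attached to words}\label{sec:words}

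Let $G$ be the simply connected Kac--Moody group of a symmetrizable Cartan matrix $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$, $i,j\in I$. It has a maximal torus $T$, unipotent subgroups $N$ and $N_-$, and Chevalley generators $E_i,F_i$. Let $L(\la)$ be the simple module of dominant highest weight $\la$, with highest weight vector $\eta_\la$. For a fundamental weight $\varpi_i$ we write $\eta_i=\eta_{\varpi_i}$, and we let $\Delta_i(g)$ be the coefficient of $\eta_i$ in $g\eta_i$. Put
$$
\bar s_i=\exp(-E_i)\exp(F_i)\exp(-E_i),\qquad B_i(z)=\exp(zE_i)\,\bar s_i .
$$
Products of the $\bar s_i$ along reduced words define lifts $\bar w$ of Weyl group elements.

Let $\ii=(i_1,\ldots,i_\ell)$ be a word in $I$, not necessarily reduced. Shrinking $I$, we assume that every letter occurs. Let $k^-$ and $k^+$ be the previous and the next position of the letter $i_k$. We set $k^-=0$ if there is no previous one, and we let $K$ be the set of $k$ for which $k^+$ exists. Put $g_k=B_{i_1}(z_1)\cdots B_{i_k}(z_k)$, and define elements of $\cP_\ii=\C[z_1,\ldots,z_\ell]$ by
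$$
x_k=\Delta_{i_k}(g_k),\qquad x_k^\sharp=\Delta_{i_k}(g_k^{-1}g_\ell),\qquad p_i=\Delta_i(g_\ell).
$$
For $k\notin K$ we have $x_k=p_{i_k}$ and $x_k^\sharp=1$. With $\ep_0=0$ and $\zeta_k=\ep_k-\ep_{k^-}$, set
\begin{equation}\label{eq:beta}
\beta_k=-\zeta_k-\zeta_{k^+}-\sum_{k<l<k^+}a_{i_li_k}\zeta_l\qquad(k\in K).
\end{equation}

We recall two facts from Shen and Weng \cite[\S\S3--4]{SW}; see also \cite{CGG, Q4}.
\begin{itemize}
\item The ring $\A_\ii=\cP_\ii[p_i^{-1}:i\in I]$ is the cluster algebra with initial seed $t_\ii=((x_k),(\beta_k))$ and frozen variables $p_i$.
\item Each $z_k$ is a mutable or frozen variable, and the $x_k^\sharp$ with $k\in K$ are the mutable variables of a seed $t^\sharp$.
\end{itemize}
If $\ii$ is a reduced word for $w$, then $g_\ell\bar w^{-1}$ runs over $N(w)=N\cap wN_-w^{-1}$. In this case $\cP_\ii=\C[N(w)]$ with its usual cluster structure, and all cluster variables lie in $\cP_\ii$ \cite{BFZ, GLS, GY}.

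Order the monomials in the $z_k$ lexicographically, comparing the exponents of $z_\ell$ first. If $f\in\cP_\ii$ has leading monomial $\prod z_k^{c_k}$, put $\nu(f)=\sum c_k\zeta_k$, and extend $\nu$ to fractions by $\nu(f/f')=\nu(f)-\nu(f')$. We have
$$
\Delta_i(gB_i(z))=z\Delta_i(g)+\Delta_i(g\bar s_i),\qquad
\Delta_i(gB_j(z))=\Delta_i(B_j(z)g)=\Delta_i(g)\quad(j\ne i).
$$
It follows that $\nu(x_k)=\ep_k$ and $\nu(x_k^\sharp/p_{i_k})=-\ep_k$. By \eqref{eq:beta}, each $\beta_k$ is lexicographically negative in the basis $(\zeta_l)$. Hence
\begin{equation}\label{eq:nu}
\deg^{t_\ii}f=\nu(f)\quad\text{whenever $f$ is pointed at $t_\ii$.}
\end{equation}

The next lemma is a form of the Donaldson--Thomas transformation of \cite{SW, Q3}. We include a proof to fix the frozen factors.

\begin{lem}\label{lem:tau}
The formulas $\tau(x_k)=x_k^\sharp/p_{i_k}$, $1\le k\le\ell$, define a twist of $\A_\ii$.
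\end{lem}

\begin{proof}
The formulas define an automorphism of the fraction field which inverts the $p_i$. By \eqref{eq:nu}, it satisfies \eqref{eq:twist} at $t_\ii$. Thus the matrix of $g$-vectors of $t^\sharp$ is $-1$. By tropical duality \cite{NZ, GHKK}, so is its matrix of $c$-vectors. This means that the variable $y_k^\sharp$ of $t^\sharp$ is $y_k^{-1}$ times a ratio of polynomials in the $y_j$ with constant term $1$ \cite{FZ4}. Therefore $\nu(y_k^\sharp)=-\beta_k=\nu(\tau(y_k))$. Both elements are Laurent monomials in the $\tau(x_j)$, so $\tau(y_k)=y_k^\sharp$.

Thus $\tau$ sends the seed $t_\ii$ to $t^\sharp$, matching the $x$-variables up to frozen monomials and the $y$-variables exactly. The mutation formulas show that this relation persists when both seeds are mutated at the same index. So $\tau$ permutes the cluster monomials and preserves $\A_\ii$.

Suppose that \eqref{eq:twist} holds at $t$, and let $t'$ be the mutation at $k$. From $x_k'=x^{[\beta_k]_+-\ep_k}(1+y_k^{-1})$ we get $\deg^t\tau(x_k')=\ep_k-[\beta_k]_+$. The map $\phi$ sends this vector to $-\ep_k$ and fixes $-\ep_j$ for $j\ne k$. By \eqref{eq:trop}, the condition \eqref{eq:twist} holds at $t'$.
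\end{proof}

\begin{prop}\label{prop:words}
Let $B^+$ be a positive basis of $\cP_\ii$ with $p_iB^+\subseteq B^+$ for all $i$. Let $B$ be the set of products of elements of $B^+$ with Laurent monomials in the $p_i$. Suppose that $B^+$ contains all $z_k$ and all monomials in the $x_k$, and that $\tau(B^+)\subseteq B$. Then $B$ is a basis of $\A_\ii$ which satisfies the conclusions of Theorem~\ref{th:crit}, and $B\cap\cP_\ii=B^+$.
\end{prop}

\begin{proof}
The set $B$ is the increasing union of the sets $(\prod_ip_i)^{-a}B^+$. So it is a positive basis of $\A_\ii$ with $B\cap\cP_\ii=B^+$, and $\tau(B)\subseteq B$. We only have to show that it is pointed at $t_\ii$.

Let $\mathbf c\in\N^\ell$. The monomial $z^{\mathbf c}$ is pointed, being a product of cluster variables. It is also an $\N$-linear combination of elements of $B^+$, and these have coefficients in $\N$ by Lemma~\ref{lem:expand}(2). One of them, say $b_{\mathbf c}$, is therefore pointed of the same degree as $z^{\mathbf c}$. By \eqref{eq:nu}, the leading monomial of the polynomial $b_{\mathbf c}$ is $z^{\mathbf c}$. The lexicographic order on $\N^\ell$ is a well-ordering, so the $b_{\mathbf c}$ span $\cP_\ii$ and hence exhaust $B^+$. Thus the elements of $B^+$ are pointed with distinct degrees, and the same follows for $B$.
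\end{proof}

\subsection{Systems of bases in tensor products}

In this subsection and the next, $G$ is a simply connected semisimple group. The element $c=\wo^{\,2}$ is central, and $c^2=1$. Let $g\mapsto g^*$ be the diagram automorphism given by $-w_0$, and put $\xi_\la=\wo\eta_\la$.

We identify $\cR=\bigoplus_\la L(\la)$ with $\C[G/N]$ by letting $v(g)$ be the coefficient of $\xi_\la$ in $g^{-1}v$. Thus $v(1)$ and $v(\wo^{-1})$ are the coefficients of $\xi_\la$ and $\eta_\la$ in $v$. The multiplication is the Cartan product, with $\eta_\la\eta_\mu=\eta_{\la+\mu}$. Put
$$
\cR_n=\cR^{\otimes n}=\bigoplus_\ula\T^\ula,\qquad \T^\ula=L(\la_1)\otimes\cdots\otimes L(\la_n).
$$
For $f\in\cR_n$ and $A_1,\ldots,A_n\in G/N$, let
$$
(\sigma f)(A_1,\ldots,A_n)=f(A_2,\ldots,A_n,cA_1),\qquad f^*(A_1,\ldots,A_n)=f(A_1^*,\ldots,A_n^*).
$$

Suppose that each $\T^\ula$ is given a basis of weight vectors, that these bases are unchanged by inserting trivial factors, and that the basis of the empty product is $\{1\}$. Their union is a basis $\sS_n$ of $\cR_n$. We call $(\sS_n)$ a \emph{positive system} if the following conditions hold.
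\begin{itemize}
\item[(S1)] Each $\ker E_i^a$ is spanned by a subset of $\sS_n$. For $b\in\sS_n$, the last nonzero term of the sequence $E_i^{(a)}b=E_i^ab/a!$ belongs to $\sS_n$.
\item[(S2)] For $b\in\sS_n$, both $b(1,-)$ and $b(-,\wo^{-1})$ belong to $\sS_{n-1}\cup\{0\}$.
\item[(S3)] The set $\sS_n^G=\sS_n\cap\cR_n^G$ is a basis of $\cR_n^G$, permuted by $\sigma$ and by $f\mapsto f^*$.
\item[(S4)] The basis $\sS_n^G$ of the algebra $\cR_n^G$ is positive.
\end{itemize}
Fix a positive system. Condition (S1) implies that
\begin{equation}\label{eq:reflect}
\bar s_ib\in\sS_n\qquad\text{if $b\in\sS_n$ and $E_ib=0$.}
\end{equation}
Indeed, let $b$ have weight $\mu$ and put $a=\langle\alpha_i^\vee,\mu\rangle$. Then $E_i^{(a)}$ maps $(\ker E_i^{a+1})_{s_i\mu}$ isomorphically onto $(\ker E_i)_\mu$. It sends basis to basis, and its inverse is $\bar s_i$.

Let $\omega^\la$ be the invariant in $L(\la^*)\otimes L(\la)$ with $\omega^\la(1,\wo^{-1})=1$. Then
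$$
\omega^\la(1,-)=\eta_\la,\qquad \omega^\la(A',cA)=\omega^{\la^*}(A,A').
$$
Write $\omega^\la_{ab}=\omega^\la(A_a,A_b)\in\cR_n^G$. For $(a,b)$ equal to $(a,a+1)$ or $(1,n)$ we call these the \emph{side functions}. They are permuted by $\sigma$, which rotates the $n$ sides.

By the Bruhat decomposition, a pair on which no $\omega^{\varpi_i}$ vanishes is $g\cdot(1,h\wo^{-1})$ for unique $g\in G$ and $h\in T$, and the $\omega^{\varpi_i}$ give coordinates on $T$. It follows that the algebra homomorphism
$$
\ev:\cR_n^G\longrightarrow\cR_{n-2},\qquad f\mapsto f(1,-,\wo^{-1}),
$$
is surjective, and that it is injective on each $(\T^\ula)^G$.

\begin{lem}\label{lem:sides}
\begin{enumerate}
\item We have $\ev(\sS_n^G)=\sS_{n-2}$.
\item Multiplication by a side function maps $\sS_n^G$ into itself.
\item Multiplication by $\eta_\la\otimes1\otimes\cdots\otimes1$ maps $\sS_n$ into itself.
\end{enumerate}
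\end{lem}

\begin{proof}
By (S2) and injectivity, $\ev$ maps $\sS_n^G$ into $\sS_{n-2}$. Surjectivity gives (1). Injectivity also shows that an element of $(\T^\ula)^G$ with image in $\sS_{n-2}$ belongs to $\sS_n^G$. Since $\ev(\omega_{1n}^\la f)=\ev(f)$, this proves (2) for the side $(1,n)$. The other sides follow by (S3). Finally, $\ev(\omega_{12}^\la)=\eta_\la\otimes1\otimes\cdots\otimes1$, so (3) follows from (1) and (2) with $n+2$ factors.
\end{proof}

Let $n=m+2$, and let $r$ be the length of $w_0$. Let $\ii$ be a concatenation of $m$ reduced words for $w_0$, so that $\ell=mr$. Put $\gamma_j=g_{jr}$ for $0\le j\le m$, and $\gamma_{-1}=\wo^{-1}$. For $j\ge1$ we have $\gamma_j=\gamma_{j-1}u_j\wo$ with $u_j\in N$, and the $j$-th block of $r$ variables $z_k$ is a system of coordinates for $u_j$. Define an algebra homomorphism
$$
\pi:\cR_n^G\longrightarrow\cP_\ii,\qquad \pi(f)=f(\gamma_m,\ldots,\gamma_0,\gamma_{-1}).
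$$
For $m\ge1$, we call $f\in(\T^\ula)^G$ a \emph{cluster monomial} if $\pi(f)$ is a cluster monomial of $\A_\ii$. Up to sign conventions, this is the cluster structure on configurations of decorated flags from \cite{FG, GS19}, where $t_\ii$ belongs to a fan triangulation of the $n$-gon. We use only the definition through $\pi$.

For $m=1$ we have $\cP_\ii=\C[N]$, and invariance of $f$ gives
\begin{equation}\label{eq:Psi}
\pi(\sigma f)=\Psi(\ev f).
\end{equation}
Here, for $v\in L(\la)$ and $u\in N$, $\Psi(v)(u)$ is the coefficient of $\eta_\la$ in $uv$.

\begin{lem}\label{lem:Bplus}
The set $B^+=\pi(\sS_n^G)$ is a positive basis of $\cP_\ii$, and $p_iB^+\subseteq B^+$. An element of $(\T^\ula)^G$ with image in $B^+$ belongs to $\sS_n^G$.
\end{lem}

\begin{proof}
Consider the tuples $(A_1,\ldots,A_n)$ on which no $\omega^{\varpi_i}_{a,a+1}$ vanishes. Multiplying $A_1,\ldots,A_{n-1}$ on the right by unique elements of $T$, we can make all these functions equal to $1$. The resulting tuple is $g\cdot(\gamma_m,\ldots,\gamma_{-1})$ for unique $g\in G$ and $z_1,\ldots,z_\ell$.

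Hence the localization of $\cR_n^G$ at the $\omega^{\varpi_i}_{a,a+1}$ is the ring of Laurent polynomials in these functions over $\cP_\ii$, and $\pi$ sets them equal to $1$. In particular $\pi$ is injective on each $(\T^\ula)^G$. By Lemma~\ref{lem:sides}(2), $\sS_n^G$ extends to a basis of the localization on which the group of Laurent monomials acts freely. Its orbits give the basis $B^+$ of $\cP_\ii$, which is positive by (S4).

The functions $\omega^{\varpi_i}(-,\wo^{-1})$ on $G$ are the $\Delta_i$ in some order. So the $p_i$ are images of side functions, and $p_iB^+\subseteq B^+$. The last assertion follows from injectivity.
\end{proof}

For $k\le r$ put $w_k=s_{i_1}\cdots s_{i_k}$. Since $(i_1,\ldots,i_r)$ is reduced, we have
\begin{equation}\label{eq:reduced}
g_kN=u_1\bar w_kN,\qquad g_kN_-=\bar w_kN_-\qquad(k\le r).
\end{equation}

\begin{lem}\label{lem:initial}
Every monomial $\prod_kx_k^{a_k}$ with $a_k\in\N$ belongs to $B^+$.
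\end{lem}

\begin{proof}
We construct, by induction on $m$, an element $f\in\sS_n^G$ such that
\begin{equation}\label{eq:fan}
f(1,A,c\gamma_m,\ldots,c\gamma_1)=\prod_{k=1}^\ell(g_k\eta_{i_k})(A)^{a_k}\qquad\text{for all }A\in G/N.
\end{equation}
Taking $A=\wo^{-1}$ then gives $\pi(\sigma^mf)=\prod_kx_k^{a_k}$. For $m=0$ take $f=1$.

Let $m\ge1$, and let $f'\in\sS_{n-1}^G$ satisfy \eqref{eq:fan} for the word $(i_{r+1},\ldots,i_\ell)$ and the exponents $a_{r+1},\ldots,a_\ell$. By (S2), $v_r=f'(1,-)$ is an $N$-invariant element of $\sS_m$. View $\cR$ as the first factor of $\cR_m$, and define
$$
v_{k-1}=\bar s_{i_k}\big(\eta_{i_k}^{a_k}\,v_k\big)\qquad(k=r,r-1,\ldots,1).
$$
The vector $\eta_{i_k}^{a_k}v_k$ is a product of vectors $\bar s_{i_{k+1}}\cdots\bar s_{i_l}v$ with $k\le l\le r$ and $v$ invariant under $N$. Each of them is killed by $E_{i_k}$, because $s_{i_l}\cdots s_{i_{k+1}}\alpha_{i_k}$ is a positive root. Lemma~\ref{lem:sides}(3) and \eqref{eq:reflect} now show that all $v_k$ lie in $\sS_m$. We have
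$$
v_0=(\wo v_r)\prod_{k\le r}(\bar w_k\eta_{i_k})^{a_k}.
$$

By Lemma~\ref{lem:sides}(1) there is $f\in\sS_n^G$ with $\ev f=v_0$. Translating all arguments by $u_1^{-1}$, we find that the left side of \eqref{eq:fan} equals
$$
f'(1,\gamma_1^{-1}A,c\gamma_1^{-1}\gamma_m,\ldots,c\gamma_1^{-1}\gamma_2)\prod_{k\le r}(u_1\bar w_k\eta_{i_k})(A)^{a_k}.
$$
The first factor is $\prod_{k>r}(g_k\eta_{i_k})(A)^{a_k}$ by the choice of $f'$. By \eqref{eq:reduced}, the remaining factors are those of \eqref{eq:fan} with $k\le r$.
\end{proof}

\begin{lem}\label{lem:rotation}
For $f\in(\T^\ula)^G$, the element $\tau(\pi(f))$ is the product of $\pi((\sigma f)^*)$ with a Laurent monomial in the $p_i$.
\end{lem}

\begin{proof}
Let $g\mapsto g^{\mathsf T}$ be the anti-automorphism of $G$ which fixes $T$ pointwise and exchanges $E_i$ with $F_i$. It preserves each $\Delta_i$. Put
$$
\theta(g)=(g^{\mathsf T})^{-1}=\wo\, g^*\,\wo^{-1},\qquad\text{so that}\quad \theta(B_i(z))=\bar s_i\exp(zE_i).
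$$
Take a point $z\in\C^\ell$ at which no $p_i$ vanishes. Write $g_\ell^{\mathsf T}=u_-hu_+\in N_-TN$, so that $\varpi_i(h)=p_i$. Since $N\bar s_iN$ is the disjoint union of the cosets $B_i(a)N$, $a\in\C$, there is a unique $z'\in\C^\ell$ whose elements $g_k'$ satisfy
$$
g_k'N=u_+\theta(g_k)N\qquad(0\le k\le\ell).
$$
We compute
$$
x_k(z')=\Delta_{i_k}\big(h^{-1}u_-^{-1}(g_k^{-1}g_\ell)^{\mathsf T}\big)=x_k^\sharp/p_{i_k}.
$$
Thus $\tau$ is the pullback by $z\mapsto z'$.

For $0\le j\le m$ we have $\gamma_j\wo^{-1}N=\gamma_{j-1}N$, and hence $\gamma_j'N=u_+\wo\gamma_{j-1}^*N$. Moreover
$$
u_+\wo\,c\gamma_m^*=c\,h^{-1}u_-^{-1}\wo\in h^{-1}\wo^{-1}N .
$$
So $\gamma'_{-1}N=u_+\wo\,c\gamma_m^*h'N$, where $h'=\wo h\wo^{-1}$. By invariance of $f$,
$$
\tau(\pi(f))=f(\gamma_{m-1}^*,\ldots,\gamma_{-1}^*,c\gamma_m^*h').
$$
The factor $h'$ multiplies the value by a character of $h$, which is a Laurent monomial in the $p_i$. What remains is $\pi((\sigma f)^*)$.
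\end{proof}

\begin{thm}\label{th:system}
Let $(\sS_n)$ be a positive system and let $n\ge3$. Then $\sS_n^G$ contains all cluster monomials. The elements of $\pi(\sS_n^G)$ are pointed at every seed, with distinct degrees satisfying \eqref{eq:trop}, and their Laurent coefficients lie in $\N$.
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:Bplus}--\ref{lem:rotation} and (S3), the only hypothesis of Proposition~\ref{prop:words} left to check is that $z_k\in B^+$.

Suppose first that $m=1$. Put $i=i_k$, and consider the functions
$$
D_w(u)=\Delta_i(\bar w_{k-1}^{-1}u\bar w)\qquad(u\in N,\ w\ge w_k).
$$
They are nonzero, since the Demazure module spanned by $N\bar w\eta_i$ contains $\bar w_{k-1}\eta_i$. By \eqref{eq:reduced}, we have $D_{w_k}=z_k$ and $D_{w_0}=\Delta_i(g_{k-1}^{-1}g_\ell)$. The latter is $p_i$ if $k^-=0$, and is $p_i\tau(x_{k^-})$ otherwise. In both cases it is a polynomial lying in the basis $B$ of Proposition~\ref{prop:words}, so it belongs to $B^+$.

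By \eqref{eq:Psi} we have $B^+=\Psi(\sS_1)$. The map $\Psi$ is injective on each $L(\la)$ and is equivariant for the right translation action of $N$. By (S1), the last nonzero $E_j^{(a)}b$ lies in $B^+$ for every $b\in B^+$. This operation sends $D_w$ to $D_{s_jw}$ when $w>s_jw\ge w_k$. Descending from $w_0$ to $w_k$ in this way, we obtain $z_k\in B^+$.

For general $m$, the triple $(\gamma_j,\gamma_{j-1},\gamma_{j-2})$ is a translate of $(u_j\wo,1,\wo^{-1})$ in $(G/N)^3$. Placing an element of $\sS_3^G$ in the corresponding three positions, with trivial factors elsewhere, shows that the variables of the $j$-th block lie in $B^+$. Now apply Proposition~\ref{prop:words} and the last assertion of Lemma~\ref{lem:Bplus}.
\end{proof}

\subsection{Mirkovi\'c--Vilonen bases}

Let $\mathrm{Gr}$ be the affine Grassmannian of the Langlands dual group $G^\vee$, with base point $o$. Let $Y_\ula$ be the variety of chains $(o=L_0,L_1,\ldots,L_n)$ in $\mathrm{Gr}$ in which the relative position of $L_{a-1}$ and $L_a$ is at most $\la_a$. Let $Y_\ula^\circ$ be the smooth open part where it equals $\la_a$ for all $a$. We write $\cI_Y$ for the intersection complex of a variety $Y$, normalized to be the constant sheaf in degree $0$ on the smooth locus.

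The geometric Satake correspondence \cite{MV} identifies $\T^\ula$ with $H^*(Y_\ula,\cI_{Y_\ula})$. For one factor, $\eta_\la$ is the class of a point of the open orbit. The MV cycles in $Y_\ula$ give a basis of $\T^\ula$ \cite{GS15, BGL}, and we now let $\sS_n$ be the union of these bases. The Chevalley generators are normalized as in \cite{BKK, BGL}. The \emph{MV basis of $\C[N]$} is $\Psi(\sS_1)$ \cite{BKK}.

We need the following results of Baumann, Gaussent and Littelmann \cite{BGL}.
\begin{itemize}
\item The MV basis of $\T^\ula$ is perfect, which gives (S1).
\item For $n=n'+n''$, the set $\sS_n$ is indexed by $\sS_{n'}\times\sS_{n''}$. The element indexed by $(b',b'')$ is $b'\otimes b''$ plus terms whose first factor has strictly higher weight than $b'$. The cases $n'=1$ and $n''=1$ give (S2).
\item The invariant elements of the MV basis form a basis of $(\T^\ula)^G$, the Satake basis, and the signed rotation $\sigma$ permutes these bases. For minuscule weights this is due to Fontaine, Kamnitzer and Kuperberg \cite{FKK}.
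\end{itemize}
The diagram automorphisms of $G^\vee$ permute the MV cycles and induce the diagram automorphisms of $G$. So (S3) holds as well.

The Satake basis has the following description \cite{FKK, GS15, BGL}. Let $\dim Y_\ula=2d$, let $F_\ula\subseteq Y_\ula$ be the locus $L_n=o$, and put $F_\ula^\circ=F_\ula\cap Y_\ula^\circ$. Then $\dim F_\ula^\circ\le d$, and restriction to $Y_\ula^\circ$ gives an isomorphism
\begin{equation}\label{eq:Satake}
(\T^\ula)^G=H^{2d}_{F_\ula}(Y_\ula,\cI_{Y_\ula})\xrightarrow{\ \sim\ }H^{2d}_{F_\ula^\circ}(Y_\ula^\circ)=H^{\mathrm{BM}}_{2d}(F_\ula^\circ).
\end{equation}
The basis consists of the classes of the $d$-dimensional components of $F_\ula^\circ$.

For $n=3$, the next proposition is the positivity of the MV basis of $\C[N]$ proved in \cite{BKK}. We adapt the degeneration used there and in \cite{AK}.

\begin{prop}\label{prop:fusion}
The Satake basis of $\cR_n^G$ is positive.
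\end{prop}

\begin{proof}
Let $f$ and $f'$ be the classes of components $Z\subseteq F_\ula^\circ$ and $Z'\subseteq F_\umu^\circ$, and put $D=\dim Z+\dim Z'$.

Consider a point $s\in\mathbb A^1$ together with a chain of $G^\vee$-bundles $\mathcal E_0,\ldots,\mathcal E_n$ on $\mathbb A^1$, where $\mathcal E_0$ is trivial and consecutive bundles are identified away from $\{0,s\}$. Let $\cY$ be the closure of the locus where $s\ne0$ and the $a$-th modification has type $\la_a$ at $0$ and type $\mu_a$ at $s$. This is a twisted product of Beilinson--Drinfeld Schubert varieties. It is $Y_\ula\times Y_\umu\times\C^\times$ over $s\ne0$, and its fiber $\cY_0$ over $0$ is the reduced variety $Y_{\ula+\umu}$ \cite{Zhu}. The open strata of the fibers therefore form an open subset $\cY^\circ$ which is smooth over $\mathbb A^1$, of relative dimension $2D$. Let $\mathsf m$ be the map to the Beilinson--Drinfeld Grassmannian given by $\mathcal E_n$, and let $\cF$ be the inverse image of the unit section.

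We use three standard properties of fusion \cite[\S\S5--6]{MV}. The restriction of $\cI_\cY$ to $\cY_0$ is the twisted product of the convolutions $\cI_{Y_{\la_a}}*\cI_{Y_{\mu_a}}$. The complex $\mathsf m_*\cI_\cY[2D+1]$ is perverse and is the intermediate extension of its restriction to $s\ne0$. The cohomology of $\cI_\cY$ along the fibers is constant on $\mathbb A^1$, and the resulting isomorphism
$$
\T^\ula\otimes\T^\umu\longrightarrow\bigotimes_a\big(L(\la_a)\otimes L(\mu_a)\big)
$$
is the permutation of the factors. No signs occur, since in our normalization all cohomology lies in even degrees.

The invariant $f\otimes f'$ defines, over $s\ne0$, a morphism from the intersection complex of the unit section to $\mathsf m_*\cI_\cY$, both shifted to be perverse. This morphism extends over $s=0$. We thus obtain a class
$$
\kappa\in H^{2D}_\cF(\cY,\cI_\cY)
$$
which restricts to $f\otimes f'$ on the fibers with $s\ne0$.

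The projection $\cI_{Y_{\la_a}}*\cI_{Y_{\mu_a}}\to\cI_{Y_{\la_a+\mu_a}}$ which is the identity on the open orbit preserves the class of a point, and so it induces the Cartan product. Applying these projections to $\kappa|_{\cY_0}$ gives $ff'$. Hence the image of $ff'$ under \eqref{eq:Satake} is the restriction of $\kappa$ to $Y^\circ_{\ula+\umu}$.

On the other hand, $\kappa|_{\cY^\circ}$ lies in $H^{\mathrm{BM}}_{2D+2}(\cF\cap\cY^\circ)$. The fiber of $\cF\cap\cY^\circ$ over $0$ has dimension at most $D$, so this class is determined by its restriction to $s\ne0$. It is therefore the fundamental class of the closure of $Z\times Z'\times\C^\times$. Its restriction to $Y^\circ_{\ula+\umu}$ is the class of the divisor of $s$ on this closure \cite[Chapter~19]{Fu}. That divisor is an $\N$-linear combination of $D$-dimensional components of $F^\circ_{\ula+\umu}$.
\end{proof}

Thus the MV bases form a positive system. Theorem~\ref{th:system}, Lemma~\ref{lem:sides}(1) and \eqref{eq:Psi} give our main result.

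\begin{thm}\label{th:MV}
Let $G$ be a simply connected semisimple group, and let $n\ge3$.
\begin{enumerate}
\item The MV basis of $\C[N]$ contains all cluster monomials of $\C[N]$.
\item Every cluster monomial $f\in\big(L(\la_1)\otimes\cdots\otimes L(\la_n)\big)^G$ belongs to the Satake basis, and $\ev f$ belongs to the MV basis of $L(\la_2)\otimes\cdots\otimes L(\la_{n-1})$.
\item Let $b$ be an element of the MV basis of $\C[N]$, or the image under $\pi$ of an element of the Satake basis. Then $b$ is pointed at every seed, its Laurent coefficients lie in $\N$, and its degrees satisfy \eqref{eq:trop}.
\end{enumerate}
\end{thm}

\begin{rem}
The theorem describes the degenerations in the proof of Proposition~\ref{prop:fusion} for cluster variables. If the classes of $Z$ and $Z'$ are monomials in a common cluster, then $Z\times Z'$ degenerates to a single component with multiplicity one. If they form an exchange pair, then it degenerates to exactly two components, each with multiplicity one.
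\end{rem}

\subsection{Relation to categorification}

We return to the canonical basis of $\T^\ula$, specialized at $q=1$. Identify $L(\la)$ with its dual by the contravariant form with $(\eta_\la,\eta_\la)=1$. The dual canonical basis then becomes a basis of $\T^\ula$.

\begin{thm}\label{th:CB}
Let $G$ be of type $ADE$. The dual canonical bases of the $\T^\ula$ form a positive system. Hence every cluster monomial in $(\T^\ula)^G$, for $n\ge3$, lies in both the dual canonical basis and the Satake basis.
\end{thm}

\begin{proof}
Condition (S1) holds for the dual of any based module \cite[\S5]{Ka}. The vectors $\xi_\la\otimes b$ and $b\otimes\eta_\la$ are fixed by the quasi-$\mathcal R$-matrix, so they are canonical whenever $b$ is. This gives (S2). Condition (S3) follows from \cite[27.2.5, 28.2.9]{Lu93} and the invariance of canonical bases under diagram automorphisms.

For (S4), enlarge the Dynkin diagram by vertices $(i,a)$, for $i\in I$ and $1\le a\le n$, with $(i,a)$ joined only to $i$. Let $U^-\subset\widetilde U^-$ be the negative parts of the two enveloping algebras, and put
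$$
\vartheta_{a,\la}=\prod_iF_{(i,a)}^{(\langle\alpha_i^\vee,\la\rangle)},\qquad
\widetilde U^\ula=U^-\vartheta_{n,\la_n}U^-\cdots U^-\vartheta_{1,\la_1}U^- .
$$
In Lusztig's geometric construction of $\widetilde U^-$, the monomials spanning $\widetilde U^\ula$ are the complexes used to categorify $\T^\ula$ in \cite{Z08, Li, We15}. In these terms, \cite[\S8]{We15} and \cite[Theorem~2.12]{BW} say the following. The space $\widetilde U^\ula$ is spanned by part of the canonical basis of $\widetilde U^-$. There is a linear surjection $\Phi:\widetilde U^\ula\to\T^\ula$ given by
$$
u_n\vartheta_{n,\la_n}\cdots u_1\vartheta_{1,\la_1}u_0\longmapsto
\varepsilon(u_0)\,u_n\big(\cdots u_2(u_1\eta_{\la_1}\otimes\eta_{\la_2})\cdots\otimes\eta_{\la_n}\big),
$$
where $\varepsilon$ is the counit. It sends each canonical basis element to a canonical basis element or to zero.

A homogeneous component of the coproduct of $\widetilde U^-$ maps $\widetilde U^{\ula+\umu}$ to $\widetilde U^\ula\otimes\widetilde U^\umu$. Its matrix in the canonical bases has entries in $\N$ \cite[14.4.13]{Lu93}. The formula for $\Phi$ shows that this map descends to the map $\T^{\ula+\umu}\to\T^\ula\otimes\T^\umu$ built from the embeddings $L(\la_a+\mu_a)\to L(\la_a)\otimes L(\mu_a)$. The latter is the transpose of the multiplication of $\cR_n$, so (S4) holds. Now apply Theorems~\ref{th:system} and~\ref{th:MV}.
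\end{proof}

Finally, let the Cartan matrix be any symmetrizable one. Let $R$ be a quiver Hecke algebra of this type \cite{KL, R08}, over any field and with any choice of its defining polynomials. Let $\ii$ be a reduced word for $w$, and let $(\cC_w,\circ)$ be the associated monoidal category of finite-dimensional graded $R$-modules. We use the following results of Kashiwara, Kim, Oh and Park \cite{KKOP1, KKOP2, KKOP3}, stated up to grading shifts.
\begin{itemize}
\item[(K1)] At $q=1$, the complexified Grothendieck ring of $\cC_w$ is $\C[N(w)]=\cP_\ii$. For $0\le j\le k\le\ell$, the function $\Delta_i(g_j^{-1}g_k)$ is the class of a simple module $M_i(k,j)$. There are surjections $M_i(\ell,k)\circ M_i(k,0)\to M_i(\ell,0)$.
\item[(K2)] Every product of modules $M_i(k,0)$ is simple. The product of $C_i=M_i(\ell,0)$ with any simple object of $\cC_w$ is simple.
\item[(K3)] There is an exact monoidal functor from $\cC_w$ to a rigid abelian monoidal category $\widetilde\cC_w$ in which the $C_i$ are invertible. The simple objects of $\widetilde\cC_w$ are the products of simple objects of $\cC_w$ with powers of the $C_i$. Its Grothendieck ring is the corresponding localization.
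\end{itemize}

\begin{thm}\label{th:KLR}
Let $R$ be any quiver Hecke algebra of symmetrizable type, over any field, and let $w$ be any element of the Weyl group. Every cluster monomial of $\C[N(w)]$ is the class of a simple module $M\in\cC_w$, and $M\circ M$ is simple.
\end{thm}

\begin{proof}
The classes of the simple modules form a positive basis $B^+$ of $\cP_\ii$. By (K1) and (K2), it contains the $z_k$ and the monomials in the $x_k$, and it is stable under multiplication by the $p_i$. By (K3), the set $B$ of Proposition~\ref{prop:words} consists of the classes of the simple objects of $\widetilde\cC_w$.

Let $M^\vee$ be the dual of $M$ in $\widetilde\cC_w$ with evaluation $M^\vee\circ M\to\mathbf 1$. Duality is an exact anti-equivalence which reverses products. So it induces an automorphism $\tau'$ of the commutative ring $\A_\ii$ which permutes $B$.

Put $i=i_k$. The surjection in (K1) gives a nonzero morphism
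$$
C_i^{-1}\circ M_i(\ell,k)\circ M_i(k,0)\longrightarrow\mathbf 1,
$$
and hence a nonzero morphism $C_i^{-1}\circ M_i(\ell,k)\to M_i(k,0)^\vee$. Both objects are simple, so this is an isomorphism. Thus $\tau'(x_k)=x_k^\sharp/p_{i_k}$ for all $k$, and $\tau'=\tau$.

Proposition~\ref{prop:words} now shows that the cluster monomials of $\C[N(w)]$ lie in $B^+$. The square of a cluster monomial is again one, so $M\circ M$ has length one.
\end{proof}

\begin{rem}
Cluster monomials belong to the dual canonical basis in every symmetrizable type \cite{Q3, Mc}. So the ungraded characters of the simple modules in Theorem~\ref{th:KLR} are given by the dual canonical basis, and they depend neither on the field nor on the defining polynomials of $R$. In finite type their classes are MV basis elements as well, by Theorem~\ref{th:MV}. Our arguments do not decide the converse question, whether every basis element whose square is a basis element must be a cluster monomial.
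\end{rem}

\end{document}
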